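# The fundamental gap in nonnegative curvature, without log-concavity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that convex domains in a closed manifold of nonnegative sectional curvature satisfy $\lambda_2-\lambda_1\ge c/D^2$, with the optimal constant $3\pi^2$ in the limit of small diameter $D$. Together with a theorem of Khan and Nguyen, this characterizes nonnegative sectional curvature by the fundamental gap. The same bounds hold for uniformly convex domains with no assumption on the curvature. We also show that the classical route to such bounds is unavailable: in dimension at least three, log-concavity of the ground states of all convex domains forces constant curvature. This disproves Lu's log-concavity conjecture for $\mathbb{CP}^N$.

## 1. Introduction

Let $M$ be a complete connected smooth Riemannian manifold of dimension $n\ge2$. A *convex domain* is a nonempty bounded open set $\Omega\subsetneq M$, any two of whose points are joined by a minimizing geodesic of $M$ lying in $\Omega$. It is *$\alpha$-convex* if, in addition, its boundary is smooth with principal curvatures at least $\alpha>0$. A *convex potential* is a bounded smooth function $V$ on $\Omega$ with $\nabla^2V\ge0$.

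We write $D$ for the diameter of $\Omega$ and $\Gamma=\lambda_2-\lambda_1$ for the gap between the first two Dirichlet eigenvalues of $-\Delta+V$. The *ground state* is the positive $L^2$-normalized first eigenfunction.

### Previous results

In $\mathbb R^n$ the ground state of a convex domain is log-concave (Brascamp–Lieb [BL]). Singer–Wong–Yau–Yau [SWYY] deduced a gap bound from this, and Andrews–Clutterbuck [AC] proved the sharp bound $\Gamma\ge3\pi^2/D^2$ for convex potentials. For $V=0$ the same bound holds on the sphere [SWW, HWZ, DSW2].

In $\mathbb H^n$ there is no such bound [BCN]. More generally, Khan and Nguyen [KN] proved that $\inf\Gamma D^2=0$ over convex domains whenever $M$ has a single plane of negative curvature. For horoconvex domains in $\mathbb H^n$, a lower bound was conjectured in [NSW]. It was proved by Khan–Saha–Tuerkoen [KST] for small domains in $\mathbb H^2$ and by Khan–Tuerkoen [KT] in general. The sharp order $D^{-3}$ for large $D$ is in [DENW1, P], and log-concavity is in [WX, DENW2, ZZ].

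For variable nonnegative curvature the problem has remained open, even in $\mathbb S^2\times\mathbb S^2$ and $\mathbb{CP}^N$; see [KTW]. The known results cover:

- surfaces satisfying conditions on the curvature and its derivatives [KNTW, KTW];
- sufficiently convex domains in conformally flat manifolds [KST, KT];
- domains in $\mathbb{CP}^2$ that are $1$-convex (Xia [X]), and domains in $\mathbb{CP}^N$ that are $\sqrt{44/5}$-convex (Cho [C]);
- certain symmetric domains in $\mathbb{CP}^N$, $N\le4$ (Hsu [H]).

These results rest on pointwise concavity estimates for the logarithm of the ground state. A conjecture of Z. Lu [DSW1], stated as open in [C], asserts that every convex domain in $\mathbb{CP}^N$ has a log-concave ground state.

### New results

**Theorem A.** *Let $K\subset M$ be compact. Consider the pairs $(\Omega,V)$ with $\Omega\subset K$ in either of the following classes.*

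- **(I)** *$M$ has $\sec\ge0$, $\Omega$ is convex, and $V$ is a convex potential.*
- **(II)** *$M$ is arbitrary, $\Omega$ is $\alpha$-convex for a fixed $\alpha>0$, and $V=0$.*

*Then the following hold, with constants depending only on $M$ and $K$, and on $\alpha$ in class (II).*

**(a)** *There is $c>0$ such that $\Gamma\ge c/D^2$.*

**(b)** *For each $\eta>0$ there is $D_0>0$ such that $\Gamma\ge(3\pi^2-\eta)/D^2$ whenever $D\le D_0$.*

The constant $3\pi^2$ is optimal in every manifold. To see this, place small copies of smooth strictly convex approximations of thin Euclidean boxes in normal coordinates. Combining Theorem A with [KN] gives the following.

**Corollary.** *A closed manifold has nonnegative sectional curvature if and only if $\inf\Gamma D^2>0$ over its convex domains (with $V=0$).*

Class (II) extends the horoconvex gap theorem to variable curvature. In a Hadamard manifold with $\sec\le-1$, smooth horoconvex domains are $1$-convex. If the isometry group is cocompact, their gap is therefore bounded below in terms of $M$ and $D$. This includes complex hyperbolic space.

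**Theorem B.** *Let $n\ge3$, and suppose that $M$ does not have constant curvature. Then $M$ contains arbitrarily small smooth strictly convex domains whose ground state (with $V=0$) has a nonconvex superlevel set. In particular, Lu's conjecture is false in $\mathbb{CP}^N$ for every $N\ge2$.*

The constants in Theorem A come from compactness arguments and are not explicit. Some dependence on $M$ is unavoidable.

**Proposition C.** *For every $n\ge3$ there are positively curved metrics on $S^n$, and convex domains in them, with $\Gamma D^2$ arbitrarily small.*

### Method

In place of log-concavity we prove that the positive part of $\nabla^2\log u$ is exponentially integrable against $u^2$, uniformly however thin the domain is (Theorem 3.1). The curvature term that obstructs the maximum principle has no pointwise sign, but it has a sign after integration, up to controlled errors (Lemma 3.2). Optimal transport turns the integral bound into spectral information. The continuity method is that of [SWYY], and the conformal change used for class (II) is the idea of [KST].

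We often use the ground state identity
$$\int|\nabla\psi|^2+(V-\lambda_1)\psi^2=\int|\nabla(\psi/u)|^2u^2,\qquad\psi\in H^1_0(\Omega).$$
We also use the IMS formula: if $q$ denotes this form and $\sum\chi_i^2=1$, then
$$\sum q(\chi_i\psi)=q(\psi)+\int\sum|\nabla\chi_i|^2\psi^2.$$

## 2. Local models

A *model* is a smooth metric $g$ on $\{|x|<r_0\}\subset\mathbb R^n$ such that
$$g_{ij}(0)=\delta_{ij},\qquad\tfrac12\le(g_{ij})\le2,\qquad\|g_{ij}\|_{C^4}\le A,\qquad\sec\ge k\ge0 .$$
In a model we put
$$\mathcal S(U)=\nabla^2U-2kUg .$$
Domains in a model lie in $\{|x|<\delta\}$, where $\delta=\delta(n,r_0,A)$ is small. In particular, short geodesics are unique there and $\mathcal S(|x|^2)\ge g$.

**Lemma 2.1.** *For either class in Theorem A there are $r_0,A,\delta,C$ and $b\ge0$ with the following properties. In normal coordinates at any $p\in K$, put $\rho=e^{2b|x|^2}$. Then $\tilde g=g/\rho$ is a model, and $\Omega\cap B_r(p)$ is $\tilde g$-convex for $r\le\delta$.*

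*Moreover, for $\lambda\ge\lambda_1(\Omega)$ the substitution $\tilde\psi=\rho^{(n-2)/4}\psi$ turns the quadratic form of $-\Delta+V-\lambda$ on $\Omega\cap B_r(p)$ into that of $-\tilde\Delta+U$, where $\mathcal S(U)\ge-C\tilde g$. It gives $\psi^2\,d\mathrm{vol}_g=\rho\,\tilde\psi^2\,d\mathrm{vol}_{\tilde g}$.*

*Proof.* In class (I) take $b=k=0$.

In class (II) choose $b>0$ with $|\sec_g|\le b/2$ on $K$. At $p$ we have $\sec_{\tilde g}=\sec_g+4b$ and $\tilde\nabla^2\rho=4b\,\tilde g$. So on a ball of uniform size, $\sec_{\tilde g}\ge k:=3b$ and $\mathcal S(\rho)\le0$. The conformal change formula gives $U=V_0-\lambda\rho$, where $V_0$ depends only on $g$ and $\rho$ and is bounded in $C^2$. Since $\lambda\ge0$, we get $\mathcal S(U)\ge-C\tilde g$.

Since $|\nabla\rho|=O(\delta)$, both $\partial\Omega\cap\overline{B_r(p)}$ and $\partial B_r(p)$ are strictly $\tilde g$-convex for small $\delta$. Hence the set of pairs in $\Omega\cap B_r(p)$ whose $\tilde g$-segment stays in $\Omega\cap B_r(p)$ is open and closed. As $\Omega\cap B_r(p)$ is $g$-convex, it is connected, and so it is $\tilde g$-convex. ∎

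Call a convex domain *regular* if there is a function $\phi$, smooth near $\overline\Omega$, with $\phi>0$ in $\Omega$, $\phi=0$ on $\partial\Omega$, and $\nabla^2\phi<0$ on $\overline\Omega$.

**Lemma 2.2.** *Every convex domain in a model is exhausted by regular domains.*

*Proof.* The distance $d$ to $\partial\Omega$ is concave, because $\sec\ge0$ [CG, Theorem 1.10]. So $d-\eta|x|^2$ is strictly concave. By the Greene–Wu approximation theorem [GW], there is a smooth $\phi$ on $\Omega$ with $\nabla^2\phi<0$ and $|\phi-d|\le2\eta$. Take the sets $\{\phi>3\eta\}$. ∎

Along such an exhaustion the eigenvalues converge, and the ground states converge in $L^2$.

## 3. Log-concavity in an integral sense

In this section we work in a model, and constants depend only on $n,r_0,A$. We write $u$ for the ground state of $-\Delta+U$ on $\Omega$, and
$$v=\log u,\qquad H=-\nabla^2v,\qquad\mu=u^2\,d\mathrm{vol}.$$

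**Theorem 3.1.** *There are $\beta,\delta,a_0>0$ with the following property. Let $\Omega\subset\{|x|<\delta\}$ be regular, and let $U\in C^\infty(\overline\Omega)$ satisfy*
$$\lambda_1(-\Delta+U)\ge0,\qquad\mathcal S(U)\ge2a^2g, \tag{3.1}$$
*where $a\ge2a_0$. Then, with $h=a-a_0$,*
$$Z:=\int_\Omega\operatorname{tr}e^{\beta(h-H)}\,d\mu\le1 .$$

### The curvature term

Let $R_\xi(X,Y)=\langle R(X,\xi)\xi,Y\rangle$, and put
$$Q_\xi=R_\xi-k(|\xi|^2g-\xi\otimes\xi).$$
The assumption $\sec\ge k$ says that $Q_\xi\ge0$.

**Lemma 3.2.** *If $\Omega$ is regular, $u\in C^\infty(\overline\Omega)$, and $\xi$ is a Lipschitz vector field vanishing on $\partial\Omega$, then*
$$\int u\,\langle Q_\xi,\nabla^2u\rangle\le C\int(|\nabla\xi|^2+|\xi|^2)\,u^2 .$$

*Proof.* We use the fact, due to Freidlin and to Phillips–Sarason, that a nonnegative $C^2$ matrix function has a Lipschitz square root. Here is the argument.

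In an orthonormal frame let $F(x,\xi)=Q_\xi+\eta|\xi|^2I$, with $0<\eta<1$. Fix a point with $|x|\le r_0/2$ and $|\xi|=1$, and diagonalize $F$ there, with eigenvectors $e_i$ and eigenvalues $f_i$. A nonnegative function $f$ with bounded $C^2$ norm satisfies $|\partial f|\le C\sqrt f$ in the interior. Applying this to $F(e_i\pm e_j,e_i\pm e_j)$ gives $|\partial F_{ij}|\le C\sqrt{f_i+f_j}$. Hence
$$\partial(\sqrt F)_{ij}=\frac{\partial F_{ij}}{\sqrt{f_i}+\sqrt{f_j}}$$
is bounded independently of $\eta$. Let $\eta\to0$ and use homogeneity in $\xi$. The columns $\sigma_l$ of $\sqrt{Q_{\xi(x)}}$ are then Lipschitz vector fields with
$$Q_\xi=\sum_l\sigma_l\otimes\sigma_l,\qquad|\sigma_l|\le C|\xi|,\qquad|\nabla\sigma_l|\le C(|\nabla\xi|+|\xi|).$$

For a smooth field $\sigma$,
$$\operatorname{div}\big(\nabla_\sigma\sigma-(\operatorname{div}\sigma)\sigma\big)=\operatorname{tr}(\nabla\sigma\circ\nabla\sigma)-(\operatorname{div}\sigma)^2+\operatorname{Ric}(\sigma,\sigma).$$
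Write $u\nabla^2u(\sigma,\sigma)=\frac12\nabla^2(u^2)(\sigma,\sigma)-(\sigma u)^2$ and integrate by parts using this identity. For compactly supported $\sigma$ we get
$$\begin{aligned}\int u\nabla^2u(\sigma,\sigma)={}&-\int(\sigma u+u\operatorname{div}\sigma)^2\\&+\frac12\int u^2\big[(\operatorname{div}\sigma)^2+\operatorname{tr}(\nabla\sigma\circ\nabla\sigma)+\operatorname{Ric}(\sigma,\sigma)\big].\end{aligned}$$
By density this holds for each $\sigma_l$. Drop the negative term and sum over $l$. ∎

### An energy inequality for the Hessian

On a regular domain $u=\phi\,\omega$, with $\omega$ smooth and positive on $\overline\Omega$. Therefore
$$H=\frac{d\phi\otimes d\phi}{\phi^2}-\frac{\nabla^2\phi}{\phi}-\nabla^2\log\omega . \tag{3.2}$$
So $H\ge c\,g/\phi$ near the boundary for some $c>0$, while the derivatives of $H$ grow at most polynomially in $1/\phi$. Thus
$$G=e^{\beta(h-H)/2}$$
and $\nabla G$ vanish to infinite order on $\partial\Omega$. No boundary terms arise in the integrations by parts below.

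**Lemma 3.3.** *There are $\beta,C_1>0$ such that (3.1) implies, for every $h$,*
$$\int|\nabla G|^2d\mu\le2\int\sum_i\big((|s_i|+C_1)^2-a^2\big)e^{\beta(h-s_i)}\,d\mu ,$$
*where $s_1,\dots,s_n$ are the eigenvalues of $H$.*

*Proof.* Subtracting $\lambda_1\ge0$ from $U$ preserves (3.1), so we may assume $\Delta v+|\nabla v|^2=U$. Let $L=\Delta+2\nabla_{\nabla v}$, which is symmetric with respect to $\mu$. Differentiating twice and commuting derivatives, as in [KNTW, KST], gives
$$(LH)(\xi,\xi)=2|H\xi|^2-\nabla^2U(\xi,\xi)+\frac2u\langle R_\xi,\nabla^2u\rangle+2\operatorname{Ric}(\xi,H\xi)+T_\xi(\nabla v),$$
where $T_\xi(X)=\nabla_X\operatorname{Ric}(\xi,\xi)-2\nabla_\xi\operatorname{Ric}(\xi,X)$. Also
$$u^{-1}\langle|\xi|^2g-\xi\otimes\xi,\nabla^2u\rangle=U|\xi|^2+H(\xi,\xi)-(\xi v)^2.$$
Since $k\ge0$, it follows that
$$(LH)(\xi,\xi)\le2|H\xi|^2-2a^2|\xi|^2+2(\operatorname{Ric}+kg)(\xi,H\xi)+\frac2u\langle Q_\xi,\nabla^2u\rangle+T_\xi(\nabla v).$$

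Take $\xi=Ge_l$, where $e_l$ is an orthonormal frame with bounded derivatives. Sum over $l$ and integrate against $\mu$. Lemma 3.2 bounds the $Q$ term. The $T$ term obeys the same bound, because $\int T_\xi(\nabla v)\,d\mu=-\frac12\int\operatorname{div}T_\xi\,d\mu$. We obtain
$$-\int\langle\nabla H,\nabla(G^2)\rangle\,d\mu\le C_0\int|\nabla G|^2d\mu+\int\operatorname{tr}\big[(2H^2+C|H|+C-2a^2)G^2\big]d\mu ,$$
where $|H|=\sqrt{H^2}$ and the constants do not depend on $\beta$ or $h$.

In an eigenbasis of $H$, the entry $(\nabla f(H))_{ij}$ equals $(\nabla H)_{ij}$ times the mean of $f'$ between $s_i$ and $s_j$. The Cauchy–Schwarz inequality for these means gives
$$-\langle\nabla H,\nabla(G^2)\rangle\ge\frac4\beta|\nabla G|^2 .$$
Choose $\beta=4/(C_0+1)$. ∎

### From the integral bound to functional inequalities

Fix this $\beta$, and take $\delta$ so small that $\varepsilon:=2D^2/\beta\le\frac1{10}$. Let $\operatorname{Ent}(\nu|\mu)=\int\log(d\nu/d\mu)\,d\nu$, and write $\|\cdot\|$ for the norm of $L^2(\mu)$.

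**Lemma 3.4.** *Suppose $\Omega$ is regular, $h>0$ and $Z\le1$. Let $\nu_0,\nu_1$ be probability measures with bounded densities with respect to $\mu$. Let $\nu_t$ be their displacement interpolation, $W$ their quadratic Wasserstein distance, and $E_t=\operatorname{Ent}(\nu_t|\mu)$. Then*
$$E_t\le(1-t)E_0+tE_1+t(1-t)\big[\varepsilon(1+E_0+E_1)-hW^2\big]. \tag{3.3}$$
*If $\nu_0=f^2\mu$ with $f$ Lipschitz, then*
$$E_0-E_1\le2W\|\nabla f\|-hW^2+\varepsilon(1+E_0+E_1). \tag{3.4}$$
*If $f$ is Lipschitz and $\mu(f\ne0)\le s\le\frac12$, then*
$$\|\nabla f\|^2\ge\max\Big\{\frac{\log^2(1/s)}{9D^2},\frac h2\Big\}\|f\|^2 . \tag{3.5}$$

*Proof.* The function $\zeta=(h-\min_is_i)_+$ is bounded, by (3.2), and $\int e^{\beta\zeta}d\mu\le2$. The entropy inequality gives $\beta\int\zeta\,d\nu_t\le E_t+1$.

Write $E_t=\operatorname{Ent}(\nu_t|\mathrm{vol})-2\int v\,d\nu_t$. The transport geodesics stay in $\Omega$, where $\operatorname{Ric}\ge0$, so the first term is convex in $t$ [CMS]. Along each transport geodesic $\gamma$,
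$$(-2v\circ\gamma)''\ge2h|\gamma'|^2-2D^2\zeta\circ\gamma.$$
Integrate this against the Green function of $[0,1]$, whose integral is $t(1-t)/2$. We find that $\sup_sE_s<\infty$ and
$$E_t\le(1-t)E_0+tE_1+t(1-t)\Big[\frac\varepsilon2(1+\sup_sE_s)-hW^2\Big].$$
This implies $1+\sup_sE_s\le2(1+E_0+E_1)$, and (3.3) follows.

For $f$ smooth and positive on $\overline\Omega$, the inequality $\operatorname{Ent}(\nu_t|\nu_0)\ge0$ gives
$$E_t-E_0\ge\int\log f^2\,d(\nu_t-\nu_0)\ge-2tW\|\nabla f\|-o(t).$$
Letting $t\to0$ in (3.3) proves (3.4), as for the HWI inequality of Otto–Villani [OV]. Lipschitz $f$ follow by approximation.

Taking $\nu_1=\mu$ in (3.4) gives, for $\|f\|=1$,
$$0.9\operatorname{Ent}(f^2\mu|\mu)-0.1\le\min\{2D\|\nabla f\|,\ \|\nabla f\|^2/h\}. \tag{3.6}$$
If $\mu(f\ne0)\le s\le\frac12$, the entropy is at least $\log(1/s)\ge\log2$. This gives (3.5). ∎

### Proof of Theorem 3.1

We first show that $Z\le1$ implies $Z\le\frac12$. Let $\Phi=\operatorname{tr}G^2$, so that $Z=\int\Phi\,d\mu$ and $|\nabla\sqrt\Phi|\le|\nabla G|$. Since $a^2-a\ge(a-1)^2$ for $a\ge1$, Lemma 3.3 gives
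$$\|\nabla\sqrt\Phi\|^2+2aZ\le\int\sum_iF(s_i)\,d\mu,\qquad F(s)=2\big((|s|+C_1)^2-(a-1)^2\big)e^{\beta(h-s)}.$$
Put $a'=a-1-C_1$. If $a_0$ is large, there are three cases.

- If $|s|\le a'$, then $F(s)\le0$.
- If $s=a'+y$ with $y>0$, then $F(s)\le2(2ay+y^2)e^{-\beta(y+a_0-1-C_1)}\le a/n$.
- If an eigenvalue $s$ is less than $-a'$, then $\Phi\ge e^{\beta(h-s)}\ge16$. Since $h\ge C_1$, we get $F(s)\le2(h-s)^2e^{\beta(h-s)}\le2\beta^{-2}\Phi\log^2\Phi$.

Hence
$$\|\nabla\sqrt\Phi\|^2+2aZ\le a+2n\beta^{-2}\int_{\{\Phi\ge16\}}\Phi\log^2\Phi\,d\mu . \tag{3.7}$$

Suppose $Z\le1$. For $i\ge1$ apply (3.5) to $f_i=\min\{(\sqrt\Phi-2^i)_+,2^i\}$, which has $\mu(f_i\neq0)\le4^{-i}$. This gives
$$i^24^i\mu(\Phi\ge4^{i+1})\le CD^2\|\nabla f_i\|^2.$$
Summing over $i$ bounds the integral in (3.7) by $CD^2\|\nabla\sqrt\Phi\|^2$. For small $\delta$ it is absorbed by the left side, and we get $Z\le\frac12$.

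Now consider the regular domains $\Omega_t=\{\phi>t\}$, $0\le t<\max\phi$. They satisfy (3.1), by domain monotonicity. The corresponding quantity $Z(t)$ is continuous, by (3.2) and dominated convergence.

As $t\to\max\phi$, the domains rescaled to unit diameter converge smoothly to a Euclidean ellipsoid, and the rescaled potentials tend to $0$. The ground state of the ellipsoid has $H>0$ everywhere [BL, KL]. Using (3.2) near the boundary, we get $H\ge c(\operatorname{diam}\Omega_t)^{-2}g$ on $\Omega_t$ for $t$ near $\max\phi$, with $c>0$ independent of $t$. So $Z(t)\to0$. Since $Z(t)$ never lies in $(\frac12,1]$, we conclude that $Z(0)\le\frac12$. ∎

**Corollary 3.5.** *Let $\Omega\subset\{|x|<\delta\}$ be any convex domain, and let $U$ be bounded and smooth and satisfy (3.1) with $a\ge2a_0$. Then $\Gamma\ge(a-a_0)/2$. Moreover, for Borel sets $S$ and $fu\in H^1_0(\Omega)$,*
$$\int_Sf^2d\mu\le\frac{C\,(\|f\|^2+\|\nabla f\|^2)}{\log(1/\mu(S))}. \tag{3.8}$$

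*Proof.* Suppose first that $\Omega$ is regular, and let $w=u_2/u$ be the ratio of the first two eigenfunctions. Both $w_+$ and $w_-$ have Rayleigh quotient $\Gamma$, and one of them is nonzero on a set of measure at most $\frac12$. So (3.5) gives the gap bound. Inequality (3.8) follows from (3.6) and
$$\nu(S)\log(1/\mu(S))\le\operatorname{Ent}(\nu|\mu)+\log2.$$
The general case follows from Lemma 2.2, first for $f\in C_c^\infty(\Omega)$ and then by density. ∎

## 4. Small domains: proof of Theorem A(b)

Take a sequence in the class with $D_j\to0$ and $D_j^2\Gamma_j\to\Gamma_\infty<\infty$. We must show that $\Gamma_\infty\ge3\pi^2$. We will show that the rescaled problems converge to a Euclidean Dirichlet problem with a convex potential, possibly in lower dimension.

Apply Lemma 2.1 at a point of $\Omega_j$, with $\lambda=\lambda_1$. Pass to a regular subdomain, add $C'|x|^2$ to the potential, and subtract the new first eigenvalue, which is nonnegative. Since $\rho\to1$ on $\Omega_j$, this can be done without changing $\Gamma_\infty$. We may thus assume that $\Omega_j$ is regular in a model, that $\lambda_1(-\Delta+U_j)=0$, and that $\mathcal S(U_j)\ge8a_0^2g$.

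Rescale lengths by $D_j^{-1}$. The metrics converge in $C^4$ to the Euclidean metric, and the domains have diameter at most $1$. By Theorem 3.1, the ground state measures $\mu_j$ satisfy (3.3) and (3.4) with $h\ge0$ and $\varepsilon\to0$.

For fixed $\tau>0$ and $z$, let $\mu_j^{\tau,z}$ be the ground state measure after adding $\tau^2|x-z|^2$ to the rescaled potential. In the original scale, Theorem 3.1 applies with $a=(\tau-o(1))D_j^{-2}$. So $\mu_j^{\tau,z}$ satisfies (3.3) and (3.4) with $h\to\tau$ and $\varepsilon\to0$.

We pass to subsequences freely.

**Step 1: the limit measure.** Let $\mu_j\to\mu$ weakly. Given compact sets $A_0,A_1$ of positive $\mu$-measure, apply (3.3) to $\mu_j$ conditioned on small neighbourhoods of them. Since $E_t\ge-\log\mu_j(\operatorname{supp}\nu_t)$, in the limit
$$\mu((1-t)A_0+tA_1)\ge\mu(A_0)^{1-t}\mu(A_1)^t.$$
By Borell's theorem [B], $\mu=u^2dx$ on a convex open subset $O$ of an affine subspace $\mathbb R^m$, with $v=\log u$ concave. Also $\operatorname{diam}O\le1$.

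**Step 2: lower semicontinuity.** Suppose that $f_j$ are Lipschitz, $f_j^2\mu_j\to\nu$ weakly, and $\int|\nabla f_j|^2d\mu_j\to e<\infty$. We claim that $\nu=f^2\mu$ for some nonnegative $f\in H^1_{\rm loc}(O)$, and
$$\int|\nabla f|^2d\mu\le e,\qquad\int f_j^2\log f_j^2\,d\mu_j\to\int f^2\log f^2\,d\mu . \tag{4.1}$$
The proof identifies Fisher information with the slope of the entropy, as in [AGS].

We may normalize the measures to have mass one. The entropies are bounded, by (3.6). Lower semicontinuity of entropy and (3.4) give
$$\operatorname{Ent}(\nu|\mu)\le\lim\operatorname{Ent}(f_j^2\mu_j|\mu_j)\le\operatorname{Ent}(\nu'|\mu)+2\sqrt e\,W(\nu,\nu').$$
This holds first for $\nu'$ with a positive continuous density with respect to $\mu$, and then by approximation for all $\nu'$ of finite entropy. The choice $\nu'=\nu$ gives the second claim in (4.1).

Next let $\nu'$ be the image of $\nu$ under $x\mapsto x+sX(x)$, with $X\in C_c^\infty(O;\mathbb R^m)$. Letting $s\to0$ gives
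$$\Big|\int f^2\operatorname{div}(u^2X)\,dx\Big|\le2\sqrt e\,\|X\|_{L^2(\nu)} .$$
So $\nabla(f^2)=2f^2Y$ with $\|Y\|_{L^2(\nu)}^2\le e$. This is the first claim.

**Step 3: the second eigenfunction.** Let $w_j$ be the ratio of the first two normalized eigenfunctions. By (3.6), the $w_j^2$ are uniformly integrable with respect to $\mu_j$. Let the joint laws of $(x,w_j)$ under $\mu_j$ converge to $\pi_x(ds)\,\mu(dx)$.

Apply (4.1) to $f_j=2+\arctan w_j$. The convergence of entropies forces equality in Jensen's inequality for the strictly convex function $s\log s$. So $\pi_x$ is a point mass $\delta_{w(x)}$ for almost every $x$. Applying (4.1) to $(w_j)_\pm$ now gives $w\in H^1_{\rm loc}(O)$ and
$$\int w\,d\mu=0,\qquad\int w^2d\mu=1,\qquad\int|\nabla w|^2d\mu\le\Gamma_\infty . \tag{4.2}$$
In particular $m\ge1$.

**Step 4: a family of convex functions.** For $\tau\in\mathbb N$ and $z\in\mathbb R^m$, let $\Theta_{j,\tau}(z)$ be the eigenvalue associated with $\mu_j^{\tau,z}$. For fixed $\tau$ these functions are locally bounded and locally equi-Lipschitz, so we may assume they converge to some $\Theta_\tau$. We claim that $\Theta_\tau$ is convex.

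Fix $z$ and $y$. Write $\mu_j^{\tau,z+y}=f^2\mu_j^{\tau,z}$, let $W$ be the distance between these two measures, and put $e=\int|\nabla f|^2d\mu_j^{\tau,z}$. The ground state identity gives
$$\Theta_{j,\tau}(z+y)-\Theta_{j,\tau}(z)=e+\tau^2|y|^2-2\tau^2\int y\cdot(x-z)\,d\mu_j^{\tau,z+y}.$$
In particular $e$ is bounded, and hence so is the relative entropy $E_0$.

Take $\nu_1=\mu_j^{\tau,z}$. Letting $t\to1$ in (3.3) gives $\tau W^2\le E_0+o(1)$. Adding (3.4) gives $\tau W^2\le W\sqrt e+o(1)$, and therefore $e\ge\tau^2W^2-o(1)$. With $p_j=2\tau^2\int(z-x)\,d\mu_j^{\tau,z}$, we obtain
$$\Theta_{j,\tau}(z+y)-\Theta_{j,\tau}(z)\ge p_j\cdot y+\tau^2(W-|y|)^2-o(1).$$
So $\Theta_\tau$ has a supporting affine function at every point, and it is convex.

Put $J_{\tau,z}(f)=\int(|\nabla f|^2+\tau^2|x-z|^2f^2)\,d\mu$. Weak convergence and Step 2 give, respectively,
$$\begin{aligned}&J_{\tau,z}(f)\ge\Theta_\tau(z)\|f\|^2&&\text{for all Lipschitz }f,\\&J_{\tau,z}(f)\le\Theta_\tau(z)&&\text{for some }f\in H^1_{\rm loc}(O)\text{ with }\|f\|=1.\end{aligned} \tag{4.3}$$

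**Step 5: the limit potential is convex.** Let $V_\tau=\Theta_\tau-m\tau$, and let $\mathcal V=\Delta v+|\nabla v|^2$. Since $v$ is concave, $\mathcal V$ is a Radon measure on $O$ that is locally bounded above, and its singular part is nonpositive.

For $\psi\in C_c^\infty(O)$ we have $\int|\nabla(\psi/u)|^2d\mu=\int|\nabla\psi|^2dx+\int\psi^2d\mathcal V$. Let $\psi_\tau$ be the normalized product of $e^{-\tau|x|^2/2}$ and a fixed radial cutoff of small support. Using its translates in (4.3) gives, locally uniformly in $O$ as $\tau\to\infty$,
$$V_\tau\le\mathcal V*\psi_\tau^2+o(1). \tag{4.4}$$

We now prove a matching lower bound. By Alexandrov's theorem, for almost every $z\in O$,
$$\nabla v(z+y)=p+By+o(|y|),\qquad\mathcal V_{\rm ac}(z)=\operatorname{tr}B+|p|^2 .$$
Fix such a $z$ and $0<\eta<1$. Choose $r$ so small that the error term is at most $\eta|y|$ for $|y|\le r$.

Let $f$ be as in the second line of (4.3). By (4.4), $\int_{|y|\ge r/2}f^2d\mu=O(1/\tau)$. Choose $\chi_1^2+\chi_2^2=1$, with $\chi_1=1$ on $\{|y|\le r/2\}$ and $\chi_1$ supported in $\{|y|<r\}$. Writing $J=J_{\tau,z}$, we have
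$$J(f)=J(\chi_1f)+J(\chi_2f)-O(1/\tau),\qquad J(\chi_2f)\ge\tfrac14\tau^2r^2\|\chi_2f\|^2 .$$
Let $X=(\tau-\eta)y+p+By$. Expanding $\|\nabla(\chi_1f)+\chi_1fX\|^2\ge0$ gives
$$J(\chi_1f)\ge\int\big(\operatorname{div}X+2X\cdot\nabla v-|X|^2+\tau^2|y|^2\big)(\chi_1f)^2d\mu .$$
The bracket equals
$$m(\tau-\eta)+\operatorname{tr}B+|p+By|^2+2X\cdot(\nabla v-p-By)+\eta(2\tau-\eta)|y|^2 ,$$
which is at least $m\tau+\mathcal V_{\rm ac}(z)-m\eta-O(r)$. Hence $\liminf V_\tau\ge\mathcal V_{\rm ac}$ almost everywhere.

The $V_\tau$ are convex on $\mathbb R^m$. So a subsequence converges locally uniformly in $O$ to a convex function $V_\infty$, and
$$V_\tau\text{ is bounded below, uniformly in }\tau,\text{ on bounded subsets of }\mathbb R^m. \tag{4.5}$$
The two bounds give $\mathcal V\le\mathcal V_{\rm ac}\le V_\infty\le\mathcal V$. Thus $\Delta u=V_\infty u$ in $O$.

**Step 6: the boundary condition.** The log-concave function $u$ is bounded. Suppose that $\ell=\limsup_{x\to x_0}u(x)>0$ at some $x_0\in\partial O$. Let $\mathcal C$ be the open tangent cone of $O$ at $x_0$. By concavity of $v$, we have $u(x_0+sy)\to\ell$ as $s\downarrow0$, for every $y\in\mathcal C$.

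Let $\bar y\neq0$ be the barycentre of $e^{-|y|^2}dy$ on $\mathcal C$. Use (4.3) with $f=e^{-\tau|x-x_0|^2/2}$ and $z=x_0+\tau^{-1/2}\bar y$. By dominated convergence,
$$\limsup_{\tau\to\infty}\frac{\Theta_\tau(z)}\tau\le\frac{\int_{\mathcal C}(|y|^2+|y-\bar y|^2)e^{-|y|^2}dy}{\int_{\mathcal C}e^{-|y|^2}dy}=m-|\bar y|^2 .$$
This contradicts (4.5). So $u\to0$ at $\partial O$.

**Step 7: conclusion.** For small $s>0$ the set $O_s=\{u>s\}$ is convex and compactly contained in $O$. The cutoff $\chi_s=(1-s/u)_+$ satisfies
$$\int|\nabla\chi_s|^2d\mu=-s\int V_\infty(u-s)_+\,dx\le Cs .$$
Test $-\Delta+V_\infty$ on $O_s$ with the span of $\chi_su$ and $\chi_suw^N$, where $w^N$ is $w$ truncated at $\pm N$. Letting $s\to0$ and then $N\to\infty$, (4.2) gives $\limsup_{s\to0}\lambda_2(O_s)\le\Gamma_\infty$.

Also $\lambda_1(O_s)\ge0$, since $u$ is a positive solution. The Andrews–Clutterbuck theorem on $O_s$ now gives $\Gamma_\infty\ge3\pi^2$. ∎

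## 5. Domains of any size: proof of Theorem A(a)

Suppose that $\Gamma_jD_j^2\to0$ along a sequence $(\Omega_j,V_j)$ in the class. By part (b), $D_j$ is bounded below, so $\Gamma_j\to0$. To avoid repeated extraction of subsequences, all limits and bounds in $j$ are taken along a fixed nonprincipal ultrafilter.

Let $q_j\ge0$ be the form of $-\Delta+V_j-\lambda_1(\Omega_j)$. For a ball $B$, let $\Lambda_j(B)$ be its lowest eigenvalue on $H^1_0(\Omega_j\cap B)$, with $\Lambda_j(B)=\infty$ if $\Omega_j\cap B=\emptyset$. Define the compact set
$$\Sigma=\{p:\ \lim_j\Lambda_j(B_r(p))<\infty\text{ for every }r>0\}.$$
Call a sequence $\psi_j\in H_0^1(\Omega_j)$ *bounded* if $\|\psi_j\|_{L^2}$ and $q_j(\psi_j)$ are bounded. By the IMS formula, smooth cutoffs preserve boundedness. It follows that the limit of $\psi_j^2\,d\mathrm{vol}$ is supported in $\Sigma$ for every bounded sequence. In particular $\Sigma\ne\emptyset$.

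### 5.1. The set $\Sigma$ is connected

**Class (II).** Let $d$ be the distance to $\partial\Omega_j$. By Riccati comparison there is $d_0>0$, independent of $j$, such that $\nabla^2(d-\frac\alpha4d^2)\le-\frac\alpha4g$ in the barrier sense where $d\le d_0$. So every segment of length $r$ in $\Omega_j$ contains a point with $d\ge\min\{d_0,\alpha r^2/32\}$.

Since $D_j$ is bounded below, such a segment starts at every point of $\Omega_j$ when $r$ is small. Hence $\Lambda_j(B_{3r}(p))$ is bounded for every $p$ in the Hausdorff limit of $\overline{\Omega_j}$. So $\Sigma$ equals this limit, which is connected.

**Class (I).** Given any sequence $N_j\to\infty$, define an effective potential
$$F(p)=\sup_{r>0}\lim_j\Lambda_j(B_r(p))/N_j\in[0,\infty].$$
It is lower semicontinuous and vanishes on $\Sigma$. If $\psi_j^2\,d\mathrm{vol}\to\nu$ with $\|\psi_j\|_{L^2}=1$, then
$$\int F\,d\nu\le\lim q_j(\psi_j)/N_j . \tag{5.1}$$
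Indeed, given a continuous $f<F$, cover $K$ by finitely many balls with $\lim\Lambda_j(B)/N_j\ge\sup_Bf$ and apply the IMS formula.

**Lemma 5.1.** *There is $\delta_1=\delta_1(M,K)>0$ such that $F$ is convex along every geodesic segment of length less than $\delta_1$.*

*Proof.* Let $\gamma:[-\ell,\ell]\to M$ have unit speed, with endpoints $p_\pm$ and $F(p_\pm)<\infty$. By lower semicontinuity it suffices to prove the midpoint inequality.

Use Fermi coordinates $(t,y)$ along $\gamma$, in which the Christoffel symbols are $O(|y|)$. For $0<\eta<1$ let
$$\mathcal E=\{\eta^2t^2+|y|^2<4\eta^2\ell^2\}.$$
On $\overline{\mathcal E}$ the covariant Hessian of $\eta^2t^2+|y|^2$ is at least $(2-C\ell^2)\eta^2I$. So $\mathcal E$ is convex for all $\eta$, provided $\delta_1$ is small.

Fix $0<\theta<1$ and $S$ with $S\ell>F(p_+)+F(p_-)+\ell^2$. For small $\eta$, the functions
$$P_s=st+\theta(t^2+|y|^2),\qquad|s|\le S,$$
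satisfy $\nabla^2P_s\ge\theta g$ on $\mathcal E$. Let $\psi_{j,s}$ be the ground state on $\Omega_j\cap\mathcal E$ for the potential $V_j+N_jP_s$.

Corollary 3.5 applies with $k=0$, after adding a constant to the potential. It shows that the gap tends to infinity, uniformly in $s$. So the variances of the coordinate functions tend to zero. Thus, whenever $s_j\to s$, the measures $\psi_{j,s_j}^2d\mathrm{vol}$ converge to a point mass at some $p\in\overline{\mathcal E}$. Comparing with test functions supported near $p_\pm$ and using (5.1), we get
$$F(p)+P_s(p)\le F(p_\pm)\pm s\ell+\theta\ell^2 . \tag{5.2}$$

By (5.2), $t(p)<0$ when $s=S$, and $t(p)>0$ when $s=-S$. The mean $\int t\,\psi_{j,s}^2$ is continuous in $s$, so we can choose $s_j$ to make it vanish. Then $t(p)=0$, and averaging the two inequalities (5.2) gives
$$F(p)\le\tfrac12(F(p_+)+F(p_-))+\theta\ell^2.$$
Let $\eta\to0$, so that $p\to\gamma(0)$, and then let $\theta\to0$. ∎

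Suppose that $\Sigma$ is the disjoint union of nonempty compact sets $\Sigma_0\ni p_0$ and $\Sigma_1\ni p_1$. Cover $K$ by finitely many open balls of radius $r$, where $4r<\min\{\delta_1,\operatorname{dist}(\Sigma_0,\Sigma_1)\}$. A *chain* is a sequence of distinct balls of the cover, with consecutive ones intersecting, that leads from $p_0$ to $p_1$. Put
$$N_j=\min_{\text{chains}}\ \max_{B\text{ in the chain}}\Lambda_j(B).$$
This is finite because $\Omega_j$ is connected. Along the ultrafilter, one fixed chain is optimal.

If $N_j$ were bounded, the closure of each ball of that chain would meet $\Sigma$. This is impossible by the choice of $r$. So $N_j\to\infty$, and we use this sequence to define $F$.

By (5.1), the closure of each ball of the optimal chain meets the compact set $\{F\le1\}$. By Lemma 5.1, this set contains the segment between any two of its points at distance less than $\delta_1$. So it contains a broken geodesic from $p_0$ to $p_1$, and a shortest path from $p_0$ to $p_1$ within it is a geodesic of $M$.

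Along this geodesic $F$ is convex and vanishes at both ends, so it vanishes identically. Every ball of the cover that meets the geodesic therefore has $\Lambda_j(B)/N_j\to0$. These balls contain a chain, which contradicts the definition of $N_j$. So $\Sigma$ is connected.

### 5.2. The contradiction

Call a ball *small* if it is centred on $\Sigma$ and has radius at most $\delta$. For a small ball $B$, let $\phi_j^B$ be the ground state on $\Omega_j\cap B$ for the potential $V_j+C'|x|^2/\rho$. Here $C'$ is fixed so that Corollary 3.5 applies in the model of Lemma 2.1. The sequence $\phi_j^B$ is bounded, by the definition of $\Sigma$. Put $\nu_j^B=(\phi_j^B)^2d\mathrm{vol}$.

The model metric and its ground state measure are uniformly comparable with $g$ and $\nu_j^B$. So Corollary 3.5 gives the following, with constants independent of $j$.

- **(P)** $\operatorname{Var}_{\nu_j^B}f\le C\int|\nabla f|^2d\nu_j^B$ for all $f\in H^1_{\rm loc}(\Omega_j\cap B)$.
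- **(U)** If $\psi_j\in H^1_0(\Omega_j\cap B)$ is bounded, then $\int_S\psi_j^2\le C/\log(1/\nu_j^B(S))$ for all Borel sets $S$.

For (P), note that $f\phi_j^B\in H_0^1$ when $f$ is bounded and has finite energy. The general case follows by truncation.

Let $u_j$ and $u_j'$ be the first two normalized eigenfunctions of $\Omega_j$, and put $\ell_j^B=\log(u_j/\phi_j^B)$. Then
$$\int|\nabla\ell_j^B|^2d\nu_j^B=q_j(\phi_j^B)\le C,\qquad\int e^{2\ell_j^B}d\nu_j^B\le1 .$$
By (P), either $\ell_j^B$ is bounded in $L^2(\nu_j^B)$, or $\ell_j^B\to-\infty$ in $\nu_j^B$-probability. In the first case we call $B$ *good*.

*All small balls are good.* Let $B'\subset B$ be small balls, and let $R_j=\phi_j^{B'}/\phi_j^B$. Then
$$\nu_j^{B'}(R_j<e^{-T})\le e^{-2T},\qquad\nu_j^B(R_j>e^T)\le e^{-2T}.$$
By (U), $\nu_j^{B'}(R_j>e^T)\le C/T$. So $\ell_j^B-\ell_j^{B'}=\log R_j$ is tight under $\nu_j^{B'}$. By (U) again, tightness or divergence of $\ell_j^B$ passes from $\nu_j^B$ to $\nu_j^{B'}$. Hence $B$ is good if and only if $B'$ is.

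Since $\Sigma$ is connected, either all small balls are good or none is. If none is, then for a cutoff $0\le\chi\le1$ supported in a small ball $B$, (U) gives
$$\lim\int\chi^2u_j^2\le\lim\int_{\{\ell_j^B>-T\}}\chi^2u_j^2+e^{-2T}=e^{-2T}$$
for every $T$. This is impossible, since $u_j^2$ concentrates on $\Sigma$.

*The ratio of the eigenfunctions becomes constant.* Let $\vartheta_j=\arctan(u_j'/u_j)$, so that $\int|\nabla\vartheta_j|^2u_j^2\le\Gamma_j$. On a small ball $B$ put $\chi=\min\{1,(2+\ell_j^B/T)_+\}$. Then
$$\int|\nabla(\chi\vartheta_j)|^2d\nu_j^B\le2e^{4T}\Gamma_j+C/T^2,\qquad\nu_j^B(\chi\ne1)\le C/T^2 .$$
Apply (P), and let $j\to\infty$ and then $T\to\infty$. This shows that $\vartheta_j$ converges in $\nu_j^B$-probability to a constant. By (U) and the connectedness of $\Sigma$, this constant $\vartheta$ is the same for all small balls.

Finally, consider
$$u_j\sin\vartheta-u_j'\cos\vartheta=(u_j^2+u_j'^2)^{1/2}\sin(\vartheta-\vartheta_j).$$
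The left side has $L^2$ norm $1$. The right side tends to $0$ in $L^2$: both eigenfunctions concentrate on $\Sigma$, and near $\Sigma$ we apply (U) to their cutoffs. This contradiction proves Theorem A(a). ∎

## 6. Failure of log-concavity: proof of Theorem B

Near an edge with opening angle $\theta$, the ground state behaves like $r^{\pi/\theta}$. We construct a convex wedge whose edge has zero acceleration at one point and whose angle has a strict minimum there.

**Step 1: the wedge.** By Schur's lemma there are $p\in M$ and a unit vector $X$ such that $R_X$ has eigenvalues $k_1>k_2$ on $X^\perp$. Take Fermi coordinates $(t,x_1,\dots,x_{n-1})$ along the geodesic $\gamma$ with $\gamma'(0)=X$, using an eigenbasis $e_i$ of $R_X$. Put $\varrho^2=t^2+|x|^2$.

The Christoffel symbols are $O(|x|)$, and $\nabla^2x_i(\partial_t,\partial_t)=-k_ix_i+O(\varrho^2)$. Let $l_i=(1+k_it^2/2)x_i$. For a vector $\xi$ with $x$-component $\xi'$, it follows that
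$$|\nabla^2l_i(\xi,\xi)|\le C\varrho^2|\xi|^2+C\varrho|\xi||\xi'|,\qquad\nabla^2|x|^2(\xi,\xi)\ge2|\xi'|^2-C\varrho^2|\xi|^2 .$$
Also $\nabla^2\varrho^4\ge\varrho^2g$ near $p$. So for large $B$ the functions
$$\phi_\pm=l_1\pm l_2-|x|^2-B\varrho^4$$
are concave near $p$. For small $\epsilon$ the domain
$$\Omega=\{\phi_+>0,\ \phi_->0\}\cap B_\epsilon(p)$$
is therefore convex. Let $u$ be its ground state.

Near $p$ use the coordinates $y=(\phi_+,\phi_-)$ and $z=(t,x_3,\dots,x_{n-1})$. The edge is $\{y=0\}$. The $t$-axis in the edge agrees with $\gamma$ up to $O(t^4)$, and along it
$$\nabla\phi_\pm=(1+k_1t^2/2)e_1\pm(1+k_2t^2/2)e_2+O(t^3).$$
So on this axis the opening angle is $\theta=\frac\pi2+\frac12(k_1-k_2)t^2+O(t^3)$. The exponent $\kappa(z)=\pi/\theta(z)$ satisfies
$$\kappa(0)=2,\qquad\partial_t\kappa(0)=0,\qquad\partial_t^2\kappa(0)<0 . \tag{6.1}$$

**Step 2: expansion at the edge.** We follow Kondrat'ev's method [Ko]. For each $z$, the matrix $\langle\nabla y_i,\nabla y_j\rangle(z,0)$ defines a Euclidean structure on the $y$-plane, in which the positive quadrant is a sector of angle $\theta(z)$. Let $r$ be the radius, and let $\omega\in[0,\pi]$ be $\kappa(z)$ times the polar angle.

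Let $\mathcal A^s$ be the space of functions near $p$ all of whose derivatives with respect to $\partial_z$, $r\partial_r$, $\partial_\omega$ are $O(r^s)$. Equivalently, one may use $\partial_z$ at fixed $y$ together with $r\partial_{y_i}$. Then
$$r^2\Delta=\mathcal L+rP,\qquad\mathcal L=(r\partial_r)^2+\kappa(z)^2\partial_\omega^2,$$
where $P$ maps each $\mathcal A^s$ to itself.

Difference quotients at fixed $y$ show that all $z$-derivatives of $u$ are in $H^1$ near $p$ and vanish on the faces. By Sobolev's inequality in $z$, they are bounded in $H^1(dy)$ uniformly in $z$. Hardy's inequality and elliptic estimates on dyadic annuli in $y$ then give $u\in\mathcal A^0$.

Suppose $u\in\mathcal A^s$ with $|s|<\inf\kappa$. Then $\mathcal Lu\in\mathcal A^{s+1}$. The $m$-th sine coefficient of $u$ in $\omega$ satisfies
$$(r\partial_r)^2u_m-m^2\kappa^2u_m\in\mathcal A^{s+1},$$
uniformly in $m$. The homogeneous solution $r^{-m\kappa}$ is excluded, since $u\in\mathcal A^s$. If $s+1$ stays away from all the numbers $m\kappa(z)$, variation of constants gives
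$$u_m=c_m(z)r^{m\kappa}+O(m^{-2}r^{s+1}),$$
and this can be differentiated in $z$. Summing in $m$ and using elliptic estimates for the remaining derivatives, we get:

- if $s+1<\inf\kappa$, then $u\in\mathcal A^{s+1}$;
- if $\sup\kappa<s+1<2\inf\kappa$, then $u-c_1(z)r^\kappa\sin\omega\in\mathcal A^{s+1}$.

Since $\kappa$ is close to $2$, we can apply this with $s=-\frac12,\frac12,\frac32$ in turn. The result is
$$u-c(z)\,r^{\kappa(z)}\sin\omega\in\mathcal A^{5/2},\qquad c\text{ smooth}. \tag{6.2}$$

**Step 3: $c(0)>0$.** For small $\eta$ let
$$\underline u=(\eta^2-|z|^2)\,r^\kappa\sin\omega+r^{5/2}(\sin\omega+\sin^2\omega).$$
Where $\kappa=2$,
$$\mathcal L\underline u=r^{5/2}\big(8+\tfrac94\sin\omega-\tfrac{39}4\sin^2\omega\big)\ge\tfrac12r^{5/2}.$$
Hence $r^2\Delta\underline u\ge\frac14r^{5/2}-O(r^{11/4})>0$ on $\{|z|<2\eta,\ r<r_1\}$, if $\eta$ and then $r_1$ are small.

The function $\underline u$ vanishes on the faces and is nonpositive on $\{|z|=2\eta\}$. On $\{r=r_1\}$ it is at most $Cu$, by Hopf's lemma. Since $u$ is superharmonic, $\underline u\le Cu$ throughout. So $c(0)>0$.

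**Step 4: a nonconvex superlevel set.** By (6.2), near $\omega=\pi/2$,
$$v=\log u=\kappa(z)\log r+v_0,$$
where $v_0$ satisfies the bounds of $\mathcal A^0$ and $r\partial_rv_0\to0$ as $r\to0$.

Consider the points with $z=0$ and $\omega=\pi/2$, as $r\to0$. For a constant $\sigma$ let $\xi=\partial_t+\sigma\,y\cdot\partial_y$, a smooth field in the coordinates $(z,y)$. By (6.1), at these points $\partial_tv=O(1)$ and $y\cdot\partial_yv\to2$. So at each of them we can choose $\sigma=O(1)$ with $\xi v=0$.

The smooth field $\nabla_\xi\xi$ vanishes at $p$, because the $t$-axis has zero acceleration there. So it is $O(r)$ at our points, while $|\nabla v|=O(1/r)$. Therefore
$$\nabla^2v(\xi,\xi)=\xi\xi v-(\nabla_\xi\xi)v=\partial_t^2\kappa(0)\log r+O(1)\longrightarrow+\infty .$$
Thus there is a short geodesic segment in $\Omega$ on which $u$ is strictly smaller at the midpoint than at both ends.

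The domains
$$\{\log\phi_++\log\phi_-+\log(\epsilon^2-d(p,\cdot)^2)>-N\}$$
are smooth and strictly convex, and they exhaust $\Omega$ as $N\to\infty$. Their ground states converge locally uniformly to $u$. The strict inequality therefore persists for large $N$. ∎

## 7. Proof of Proposition C

Write points of $\mathbb R^n$ as $(y,z)\in\mathbb R^{n-1}\times\mathbb R$. For a convex body $Y$ symmetric in $z$, let $\lambda(Y)$ be the first Dirichlet eigenvalue of $\partial Y\cap\{z>0\}$. It is continuous under Hausdorff convergence, since under radial projection the boundary metrics are uniformly bi-Lipschitz and converge almost everywhere. Let
$$Y_0=\{2|y|+|z|\le1\}\ \supset\ Y_1=\{|y|\le\tfrac1{20},\ |z|\le\tfrac9{10}\}.$$
The upper half of $\partial Y_0$ is a cone of dimension $n-1\ge2$ and slant height $\sqrt5/2$. So $\lambda(Y_0)\ge\frac45j_{0,1}^2>4$, where $j_{0,1}$ is the first zero of the Bessel function $J_0$. The test function $\sin(5\pi z/9)$ gives $\lambda(Y_1)\le(5\pi/9)^2<4$.

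In $\mathbb R\times\mathbb R^n$, with first coordinate $x$, take the convex hull of $\{0\}\times Y_0$ and $\{\pm1\}\times Y_1$. Approximate it by a smooth body with positive principal curvatures that is symmetric in $x$ and in $z$. We can arrange that its sections $Y^x$ satisfy $\lambda(Y^{x_1})<4<\lambda(Y^0)$ for some $x_1$.

Stretch this body by a factor $L$ in $x$. Its boundary $M_L$ has positive curvature. The half $\Omega=M_L\cap\{z>0\}$ is convex, by reflection in $z$, and has $D=O(L)$.

Away from the two tips, the metric is within a factor $1+O(1/L)$ of $dx^2+g_{\partial Y^{x/L}}$. So $\lambda_1(\Omega)<4$ for large $L$. On the other hand, there are fixed $\eta,c>0$ such that functions supported in $\{|x|<2\eta L\}$ have Rayleigh quotient at least $4+c$.

Let $\chi$ be a cutoff supported there, equal to $1$ on $\{|x|\le\eta L\}$, with $|\nabla\chi|=O(1/L)$. The ground state identity gives
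$$c\int\chi^2u^2\le\int|\nabla\chi|^2u^2=O(L^{-2}).$$
The odd test function $u\cdot\max\{-1,\min\{1,x/(\eta L)\}\}$ then gives $\Gamma=O(L^{-4})$. Hence $\Gamma D^2\to0$. ∎
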